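\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{cond}{Condition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\RRR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\del}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\gotB}{\mathfrak{B}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
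\newcommand{\calV}{\mathcal{V}}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{\bf Lower-dimensional invariant tori of any codimension\\
for arbitrary reversible perturbations\\ of convex Hamiltonian functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study analytic quasi-integrable Hamiltonian systems at a resonance of
arbitrary multiplicity. The integrable part is convex or, more generally,
non-degenerate and convex in the resonant actions. The perturbation is only
required to be time-reversible, and it is completely arbitrary if the
multiplicity is one. We prove that, for most frequencies, at least one of the
lower-dimensional tori foliating the resonant torus survives. In the convex case
we prove more: the whole Mather set with the resonant rotation vector is a union
of such analytic tori. No non-degeneracy condition is imposed on the
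perturbation, at any order. The proof uses cut-off functions to define
approximate tori for all values of the parameters, and then shows that the
cut-offs are inactive on the tori which maximise the energy at fixed actions.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:1}

Let us consider a system with $n=d+r$ degrees of freedom, $d,r\ge1$, and
Hamiltonian function
\begin{equation}\label{eq:H}
H(\theta,I)=H_0(I)+\e f(\theta,I),\qquad
\theta=(\al,\be)\in\TTT^d\times\TTT^r,\quad I=(A,B)\in\RRR^d\times\RRR^r .
\end{equation}
Let $\Omega\subset\RRR^d$ be compact, and let $\om\mapsto I_\om=(A_\om,B_\om)$ be a
real-analytic map, defined near $\Omega$, such that $\del_IH_0(I_\om)=(\om,0)$.
The functions $H_0$ and $f$ are real for real arguments and holomorphic for
$|\Imm\theta|<\sigma_0$ and $I$ in a complex neighbourhood $\mathcal U$ of
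$\{I_\om:\om\in\Omega\}$. We normalise $f$ so that $|f|\le1$ in that domain.

When $\e=0$ the torus $I=I_\om$ is resonant with multiplicity $r$, provided $\om$
is non-resonant, and it splits into the $d$-dimensional invariant tori
$\be=\mathrm{const}$. We ask whether one of these survives, whatever $f$ is.
Set
\[
J=\begin{pmatrix}0&\uno\\-\uno&0\end{pmatrix},\qquad X=J\nabla H,\qquad
\del_\om=\om\cdot\del_\psi .
\]
An \emph{invariant torus with frequency $\om$} is a real-analytic embedding
$K:\TTT^d\to\TTT^n\times\RRR^n$ such that $\del_\om K=X(K)$. It has
\emph{real exponents} if the linearised flow is reducible to a constant matrix
$\La$ with real spectrum, that is $\del_\om W=DX(K)W-W\La$ for some analytic
$W:\TTT^d\to\mathrm{GL}(2n,\RRR)$. We fix $\tau>d-1$ and, for $\gamma>0$, define
\[
\Omega_\gamma:=\{\om\in\Omega:\ |\om\cdot\nu|\ge\gamma|\nu|^{-\tau}
\ \text{ for all }\nu\in\ZZZ^d\setminus\{0\}\}.
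\]

\begin{cond}\label{cond:1}
For $\om\in\Omega$ the matrix $\del_I^2H_0(I_\om)$ is invertible and its block
$\del_B^2H_0(I_\om)$ is positive definite.
\end{cond}

This holds in particular if $H_0$ is convex, i.e.\ if $\del_I^2H_0>0$.

\begin{cond}\label{cond:2}
Either $r=1$, or the system is reversible in the following sense: $B_\om=0$, and
$H_0$ and $f$ are invariant under $\varrho(\al,\be,A,B):=(-\al,\be,A,-B)$.
\end{cond}

\begin{theorem}\label{thm:1}
Assume Conditions \ref{cond:1} and \ref{cond:2} and fix $\gamma>0$. There are
positive constants $\e_0,\sigma,C$, independent of $f$, with the following property.
For $|\e|<\e_0$ there is a set $Z\subset\Omega$, with $\meas Z\le C|\e|$, such that
for each $\om\in\Omega_\gamma\setminus Z$ the system \eqref{eq:H} has an invariant
torus $K$ with frequency $\om$ and real exponents. Moreover, for some
$\be_0\in\TTT^r$,
\begin{equation}\label{eq:close}
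|K(\psi)-(\psi,\be_0,I_\om)|\le C|\e|\qquad\text{for }|\Imm\psi|<\sigma .
\end{equation}
\end{theorem}

Since $\meas(\Omega\setminus\Omega_\gamma)\to0$ as $\gamma\to0$, the frequencies for
which no torus survives lie in a set whose measure tends to zero with $\e$,
uniformly in $f$.

In the convex case the tori have a variational meaning. A $C^2$ Hamiltonian on
$\TTT^n\times\RRR^n$ is called \emph{Tonelli} if it is superlinear in $I$ and
$\del_I^2H>0$; let $L$ be its Lagrangian. An invariant probability measure is
\emph{minimising} if it minimises the average of $L$ among the invariant
probability measures with the same rotation vector (the average of $\dot\theta$).
The \emph{Mather set} of a rotation vector is the closure of the union of the
supports of the corresponding minimising measures \cite{Ma}; we view it as a
subset of phase space.

\begin{theorem}\label{thm:2}
In the setting of Theorem \ref{thm:1}, suppose that $H$ agrees with a Tonelli
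Hamiltonian at the real points of its domain. Then for each
$\om\in\Omega_\gamma\setminus Z$ the Mather set of the rotation vector $(\om,0)$ is a
non-empty disjoint union of invariant tori with frequency $\om$. Each of them has
real exponents and satisfies \eqref{eq:close} for some $\be_0$.
\end{theorem}

\begin{rmk}\label{rmk:osc}
Reversibility is automatic for mechanical systems made of $d$ oscillators and
$r$ rotators,
\[
H=\sum_{j=1}^d\Bigl(\frac{p_j^2}{2}+V_j(q_j)\Bigr)+\frac{|B|^2}{2}+\e V(q,\be),
\]
with analytic potentials. Indeed, if the angle $\al_j$ of the $j$-th oscillator is
counted from a turning point, then $q_j$ is even in $\al_j$. Condition \ref{cond:1}
holds wherever each period has non-zero derivative with respect to the energy.
Thus Theorem \ref{thm:1} applies to \emph{every} coupling $V$, for all $d$ and $r$.
\end{rmk}

A long-standing conjecture asserts that, for convex $H_0$, most resonant tori of
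multiplicity $r$ leave at least $r+1$ tori of dimension $d$ under any small
perturbation; see \cite{CKLY} and the introduction of \cite{CG2}. The case $d=1$
is due to Bernstein and Katok \cite{BK}, and the case $r=1$ to Cheng \cite{C1,C2}.
For $d,r\ge2$ the results known to us for convex $H_0$ require some
non-degeneracy of the perturbation, either at first order
\cite{Tre,E,CW,CKLY,G} or at a higher order \cite{QLY}. Certain degenerate normal
forms are treated in \cite{DJL}, again under assumptions on the normal
equilibrium.

Without such assumptions, even the existence of one torus for $r>1$ is recorded as
an open problem by Corsi and Gentile \cite{CG2}. They solve it for reversible
perturbations $f(\al,\be)$ of the forced system $H_0=\om\cdot A+|B|^2/2$, where $\om$
is a fixed external frequency. The other results we know of for arbitrary
perturbations concern Hamiltonians of saddle type, concave in $A$ and convex in
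$B$: see \cite{PK,CFG} for $r=1$ and Trujillo \cite{Tru} for any $r$. None of them
covers a convex $H_0$.

Theorem \ref{thm:1} settles the existence problem, for most frequencies, for all
reversible perturbations of convex Hamiltonians and all $d$ and $r$. It also allows
any signature in the non-resonant actions. Theorem \ref{thm:2} is the resonant
counterpart of the fact that maximal KAM tori are Mather sets. As far as we know it
is new even for $r=1$, where it requires nothing of $f$; for $r=1$ we do not claim
Theorem \ref{thm:1} as new. We do not obtain $r+1$ tori, and we do not treat
non-reversible perturbations when $r\ge2$. Theorem \ref{thm:2} is in fact false for
those, and the order of its exceptional set is optimal; see
Remarks \ref{rmk:sharp1} and \ref{rmk:sharp2}.

The main idea comes from Corsi, Feola and Gentile \cite{CFG}; see also
\cite{CG1,CG2}. One inserts cut-off functions, so as to have an auxiliary solution
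for every value of the phase $\be$. One then chooses $\be$ at an extremum, where a
second derivative has a sign, and this sign shows that the cut-offs never acted.
The use of reversibility for $r>1$ is taken from \cite{CG2}. As explained at the
end of \cite{CFG}, for convex $H_0$ the sign obtained at fixed frequency does not
control the small divisors. Our new step is to maximise the \emph{energy at fixed
actions}, which gives the right sign for every signature. The price is that the
frequency becomes an unknown, which may jump with the maximiser; a measure argument
shows that most frequencies are attained all the same. Finally, the auxiliary tori
which are not invariant are used to build a subsolution of the Hamilton--Jacobi
equation, and this gives Theorem \ref{thm:2}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The auxiliary solution}\label{sec:2}

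By compactness it is enough to prove the theorems with $\Omega$ replaced by a small
ball centred at an arbitrary point $\om_0\in\Omega$. We fix a small closed ball
$\mathcal D\subset\mathcal U\cap\RRR^n$ centred at $I_{\om_0}$ and a closed ball
$\mathcal O\subset\RRR^d$ centred at $\om_0$, and set $\sigma=\sigma_0/4$.
From now on $C,C_m,\dots$ and the constants implied by $O(\cdot)$ may depend on
$H_0$, on the domains and on $\gamma,\tau$, but not on $f$ or $\e$.

\subsection{Range and bifurcation equations}

We write $\av{\cdot}$ for the average over $\psi\in\TTT^d$ and
$\del_i=\del_{\psi_i}$. The components of $\xi\in\RRR^{2n}$ are denoted by
$\xi=(\xi_\theta,\xi_I)=(\xi_\al,\xi_\be,\xi_A,\xi_B)$, and $\iota:\RRR^d\to\RRR^{2n}$
is the inclusion $\iota\psi=(\psi,0,0,0)$. We look for tori of the form
\[
K(\psi)=\iota\psi+y+v(\psi),\qquad y=(0,\be,\bar I),\qquad \av{v}=0,
\]
together with a matrix $W(\psi)$ such that $\av{W}=\uno$, a constant vector $\la$ and a
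constant matrix $\La$. Define the errors
\begin{equation}\label{eq:ER}
E:=\del_\om K-X(K)+\la,\qquad R:=\del_\om W-DX(K)W+W\La .
\end{equation}
The range equations are $E=0$ and $R=0$, and the bifurcation equation is $\la=0$.
Here $\la$ is a counterterm in the sense of Moser \cite{Mo}, while $\La$ plays the
role of the self-energies of \cite{CFG}. For any vector function $\xi$ one has
\begin{equation}\label{eq:conj}
(\del_\om-DX(K))(W\xi)=W(\del_\om-\La)\xi+R\xi .
\end{equation}
The parameters are
\[
x=(\be,\bar I,\om,\e)\in P:=\TTT^r\times\mathcal D\times\mathcal O\times[-\e_1,\e_1],
\]
with $\e_1$ to be chosen. If $X_0=J\nabla H_0$, then for $\e=0$ the range equations
are solved by
\begin{equation}\label{eq:zero}
v_0=0,\qquad W_0=\uno,\qquad \la_0=X_0(y)-\iota\om,\qquad \La_0=DX_0(y),
\end{equation}
and $\La_0^2=0$.

Let $\Sigma(\La)$ be the set of the numbers $\zeta$ and $\zeta\pm\zeta'$, where
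$\zeta,\zeta'$ are eigenvalues of $\La$. We call the pair $(\om,\La)$
\emph{$(N,\gamma')$-non-resonant} if
\[
|\ii\,\om\cdot\nu-\zeta|\ge\gamma'|\nu|^{-\tau}\qquad
\text{for all }\zeta\in\Sigma(\La)\text{ and }0<|\nu|\le N .
\]
Two elementary facts hold for $\om,\La,\La'$ in bounded sets.
\begin{itemize}
\item[(a)] The Hausdorff distance between $\Sigma(\La)$ and $\Sigma(\La')$ is at most
$C|\La-\La'|^{1/2n}$. Indeed $|\det(\zeta-\La')|\le C|\La-\La'|$ for each eigenvalue
$\zeta$ of $\La$.
\item[(b)] If $(\om,\La)$ is $(N,\gamma/8)$-non-resonant and $0<|\nu|\le N$, the maps
\[
\xi\mapsto(\ii\,\om\cdot\nu-\La)\xi,\qquad
\Xi\mapsto\ii\,\om\cdot\nu\,\Xi-[\La,\Xi],\qquad
\Xi\mapsto\ii\,\om\cdot\nu\,\Xi+\La^T\Xi+\Xi\La
\]
have inverses bounded by $C|\nu|^{4n^2(\tau+1)}$, by Cramer's rule.
\end{itemize}
We also set $\tau_1:=2n(\tau+2)$.

\subsection{Iteration with cut-off functions}

\begin{defi}
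Given a matrix function $\La(x)$ and $1\le N\le\infty$, we say that $x$ has
Property $N$ if $(\om,\La(x))$ is $(N,\gamma/2)$-non-resonant.
\end{defi}

The next lemma is a KAM statement of a standard kind, in the spirit of
\cite{Mo,P}. We include the proof because we need it for finite $N$, and for
matrices which may have multiple eigenvalues.

\begin{lemma}\label{lem:kam}
There exist $\e_1>0$ and real functions $v,W,\la,\La$ of $x\in P$, with $v$ and $W$
analytic in $\psi$, $\av v=0$ and $\av W=\uno$, such that the following holds.
\begin{itemize}
\item[(i)] They are $C^\infty$ in $x$. Each of their $x$-derivatives, and $W^{-1}$, is
bounded by a constant for $|\Imm\psi|<\sigma$. For $\e=0$ they reduce to \eqref{eq:zero}.
\item[(ii)] If $x$ has Property $N$, then
$|\del_x^kE|+|\del_x^kR|\le C_{k,m}N^{-m}$ at $x$, for all $\psi\in\TTT^d$ and all
$k,m\ge0$.
\item[(iii)] In the reversible case, if $\bar I=(\bar A,0)$, one has
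$v(-\psi)=\varrho v(\psi)$, $W(-\psi)=\varrho W(\psi)\varrho$, $\varrho\la=-\la$ and
$\varrho\La\varrho=-\La$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_s$ be the supremum norm for $|\Imm\psi|<s$. For a small constant $e_0$ set
\[
e_j=e_0^{(3/2)^j},\quad s_j=\sigma(1+2^{-j}),\quad
N_j=4^j\,\frac{16}{\sigma}\log\frac1{e_0},\quad
\rho_0=\e_1=e_0^2,\quad\rho_{j+1}=\rho_jN_j^{-\tau_1}.
\]
We define recursively $P_0=P$ and
\[
P_{j+1}=\{x\in P_j:\ (\om,\La_j(x))\text{ is $(N_j,\gamma/4)$-non-resonant}\},
\]
and call $\calP_j$ the complex $\rho_j$-neighbourhood of $P_j$. Starting from
\eqref{eq:zero}, we shall construct $z_j=(v_j,W_j,\la_j,\La_j)$, holomorphic in
$x\in\calP_j$, with $\av{v_j}=0$ and $\av{W_j}=\uno$, such that
\begin{equation}\label{eq:ind}
\|E_j\|_{s_j},\ \|R_j\|_{s_j}\le e_j\ \text{ on }\calP_j,\qquad
\|z_{j+1}-z_j\|_{s_{j+1}}\le e_j^{1/2}\ \text{ on }\calP_{j+1}.
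\end{equation}
In the iteration the constants $C$ do not depend on $e_0$. The first bound holds for
$j=0$, because $E_0$ and $R_0$ are $O(\e)$. The second keeps $z_j$ within $2e_0^{1/2}$
of $z_0$, so that $K_j$ stays well inside the domain of $H$ and $W_j$ is invertible.

\smallskip\noindent\emph{The step.}
Suppose $z_j$ has been constructed. By the Cauchy estimate, $\La_j$ varies by at most
$CN_j^{-\tau_1}$ within distance $\rho_{j+1}$ of a point of $P_{j+1}$. By (a), the pair
$(\om,\La_j)$ is then $(N_j,\gamma/8)$-non-resonant on $\calP_{j+1}$, if $e_0$ is small.

Drop the index $j$ from the functions. Let $\Pi$ and $\Pi^\perp$ be the projections on
the Fourier modes $0<|\nu|\le N_j$ and $|\nu|>N_j$, and set
$\calL=(\del_\om-\La)^{-1}\Pi$ and $\calL'=(\del_\om-[\La,\cdot\,])^{-1}\Pi$.
If the strip is reduced by $\sigma2^{-j-3}$, then $\calL$ and $\calL'$ have norm at most
$C^{j+1}$ by (b), and $\Pi^\perp$ has norm at most
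$C^{j+1}\exp(-N_j\sigma2^{-j-4})\le C^{j+1}e_j$.

Put $F=W^{-1}(E+\hat\la)$, where the constant vector $\hat\la$ is fixed by the linear
equation $\av F=\La\av{W\calL F}$. The matrix of this equation is
\[
\av{W^{-1}}-\La\av{W\calL(W^{-1}-\uno)}=\uno+O(e_0^{1/2})
\]
uniformly in $j$, since averages are computed on the real torus and $s_j>\sigma$.
Hence $|\hat\la|\le Ce_j$. Define
\[
\xi=\av{W\calL F}-\calL F,\qquad v_+=v+W\xi,\qquad\la_+=\la+\hat\la .
\]
Then $\av{v_+}=0$ and $(\del_\om-\La)\xi=-\av F-\Pi F$. By \eqref{eq:conj},
\[
E_+=W\Pi^\perp F+R\xi-\bigl(X(K+W\xi)-X(K)-DX(K)W\xi\bigr).
\]
Next put $R'=R-(DX(K_+)-DX(K))W$ and $F'=W^{-1}R'$, and define
\[
\Xi=\av{W\calL'F'}-\calL'F',\quad \hat\La=[\La,\av\Xi]-\av{F'},\quad
W_+=W(\uno+\Xi),\quad\La_+=\La+\hat\La .
\]
Then $\av{W_+}=\uno$ and $\del_\om\Xi-[\La,\Xi]+\hat\La=-\av{F'}-\Pi F'$, so that
\[
R_+=W\Pi^\perp F'+R'\Xi+W\Xi\hat\La .
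\]
In the strip of width $s_{j+1}$ the increments are bounded by $C^{j+1}e_j$ and the new
errors by $C^{j+1}e_j^2$. This gives \eqref{eq:ind} for $e_0$ small.

The step preserves reality, and it does nothing when $E=R=0$, in particular when
$\e=0$. In the reversible case $X\circ\varrho=-\varrho X$. If $\varrho y=y$, the involution
\[
(v,W,\la,\La)\mapsto
\bigl(\varrho v(-\cdot),\,\varrho W(-\cdot)\varrho,\,-\varrho\la,\,-\varrho\La\varrho\bigr)
\]
sends $(E,R)$ to $(-\varrho E(-\cdot),-\varrho R(-\cdot)\varrho)$, commutes with the
step and fixes $z_0$. So it fixes every $z_j$.

\smallskip\noindent\emph{The cut-offs.}
By mollifying a characteristic function we obtain a smooth function
$0\le\chi_j\le1$ of the real parameter $x$ which equals $1$ within distance $\rho_j/4$
of $P_j$, vanishes at distance larger than $\rho_j/2$, and satisfies
$|\del_x^k\chi_j|\le C_k\rho_j^{-k}$. Define
\[
z=(v,W,\la,\La):=z_0+\sum_{j\ge0}\chi_{j+1}\,(z_{j+1}-z_j).
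\]
The $k$-th derivatives of the $j$-th term are bounded by
$C_ke_j^{1/2}\rho_{j+1}^{-k}$. Once $e_0$ is fixed this is at most $C_{k,m}N_j^{-m}$,
because $\log(1/\rho_j)$ grows only quadratically in $j$. This proves (i) and (iii).

Suppose that $x$ has Property $N$, with $N<\infty$. If $x\in P_j$, then
$\chi_1=\dots=\chi_j=1$ near $x$, so that $|\La(x)-\La_j(x)|\le2e_j^{1/2}$. We may
assume $e_0$ so small that, by (a), the sets $\Sigma(\La(x))$ and $\Sigma(\La_j(x))$ are
within $\gamma N_j^{-\tau}/4$ of each other. Hence $x\in P_j$ and $N_j\le N$ imply
$x\in P_{j+1}$. Therefore $x\in P_j$ for the first $j$ such that $N_j>N$. For this $j$
all the derivatives of $z-z_j$, $E_j$ and $R_j$ at $x$ are $O(N_j^{-m})$ for every $m$.
This proves (ii); the case $N=\infty$ follows by letting $N\to\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Consequences of the non-resonance assumption}\label{sec:3}

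In this section we assume Property $N$ and relate the spectrum of $\La$ to the second
derivative of the energy. The assumption will be removed in Section \ref{sec:4}.
Throughout, $\e$ is taken small enough.

\subsection{The energy at fixed actions}

Writing $K=(K_\theta,K_I)$, define the \emph{actions} of $K$ by
$\calA_i:=\av{K_I\cdot\del_iK_\theta}$, for $i=1,\dots,d$. We determine $\bar I$ and
$\om$ as functions of $(\be,a,\e)$ through the equations
\begin{equation}\label{eq:fix}
\la_\theta=0,\qquad\calA=a .
\end{equation}
For $\e=0$ they read $\del_IH_0(\bar I)=(\om,0)$ and $\bar A=a$. Since $\del_B^2H_0$ is
invertible, near $A_{\om_0}$ they have the non-degenerate solution
\[
\bar I=(a,B(a)),\qquad\om=\nabla h(a),\qquad\text{where }h(a):=H_0(a,B(a)),
\]
and $\nabla h(A_\om)=\om$. By Lemma \ref{lem:kam}(i) and the implicit function theorem,
\eqref{eq:fix} has a unique nearby solution for all $\be\in\TTT^r$ and $a\in2\gotB$. Here
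$\gotB$ is a small ball centred at $A_{\om_0}$, and $t\gotB$ is the concentric ball dilated
by $t$. The solution is smooth, with all derivatives bounded by constants.

In the reversible case $\la_\be$ vanishes when $\bar B=0$, by Lemma \ref{lem:kam}(iii).
The other equations can be solved with $\bar B=0$, so $\bar B=0$ by uniqueness, and the
symmetries of Lemma \ref{lem:kam}(iii) hold.

From now on $K,W,\la,\La,\om$ are regarded as functions of $(\be,a)$. Define the
\emph{energy}
\[
U(\be,a):=\av{H(K)} .
\]
Then $U-h=O(\e)$, together with each derivative.

Set $\varpi(\xi,\eta):=\xi\cdot J\eta=\xi_\theta\cdot\eta_I-\xi_I\cdot\eta_\theta$, so that
$\nabla H\cdot\eta=\varpi(X,\eta)$. At a point with Property $N$ we write $F\approx G$ if
$|F-G|\le C_mN^{-m}$ on $\TTT^d$ for every $m$, with $C_m$ independent of $N$ and of the
point. For $N=\infty$ this means $F=G$.

\begin{lemma}\label{lem:var}
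Assume Property $N$. Then
\[
\om\approx\del_aU,\qquad\la\approx(0,0,0,-\del_\be U),\qquad
\del_\be\la\approx(0,0,0,-\del_\be^2U).
\]
\end{lemma}

\begin{proof}
Let $\dd$ be the differential in $(\be,a)$. An integration by parts gives
\begin{equation}\label{eq:dA}
\dd a_i=\dd\calA_i=\av{\varpi(\del_iK,\dd K)} .
\end{equation}
Moreover
\begin{equation}\label{eq:curl}
\varpi(\del_iK,\del_jK)=\del_j(K_I\cdot\del_iK_\theta)-\del_i(K_I\cdot\del_jK_\theta)
\end{equation}
has zero average. Insert $X(K)=\del_\om K+\la-E$ into $\dd U=\av{\varpi(X(K),\dd K)}$ and
into $0=\av{\varpi(X(K),\del_iK)}$. Since $\la_\theta=0$ and $\av v=0$, we find
\[
\dd U=\om\cdot\dd a-\la_B\cdot\dd\be-\av{\varpi(E,\dd K)},\qquad
\la_{A_i}=-\av{\varpi(E,\del_iK)} .
\]
These identities hold for all $(\be,a)$, so they can be differentiated. The assertion
follows from Lemma \ref{lem:kam}(ii).
\end{proof}

\subsection{Symmetries}

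Define the constant matrices
\[
Y:=\av{W^TJW},\qquad S:=Y\La .
\]
The matrix $Y$ is antisymmetric, $Y=J+O(\e)$, and $S=-\nabla^2H_0+O(\e)$. The following
identities come from the Hamiltonian structure; for maximal tori, computations of this
kind can be found in \cite{LGJV}.

\begin{lemma}\label{lem:sym}
Assume Property $N$. Then
\begin{gather}
W^TJW\approx Y,\qquad S^T\approx S,\qquad Y\av{W^{-1}}\approx J,\label{eq:sym1}\\
\del_\psi K\approx W\iota,\qquad\La\iota\approx0,\qquad\iota^TY\iota\approx0,\qquad
\varpi(\del_iK,\del_jK)\approx0 .\label{eq:sym2}
\end{gather}
\end{lemma}

\begin{proof}
Since $DX^TJ+J\,DX=0$, the matrix $\Xi=W^TJW$ satisfies
\[
\del_\om\Xi+\La^T\Xi+\Xi\La=R^TJW+W^TJR\approx0 .
\]
The modes $0<|\nu|\le N$ of $\Xi$ are controlled by (b), and those with $|\nu|>N$ by
analyticity. So $\Xi\approx Y$. The average of the equation gives
$\La^TY+Y\La\approx0$, that is $S^T\approx S$. The average of $YW^{-1}\approx W^TJ$ gives
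the last relation in \eqref{eq:sym1}.

Differentiating $E$ in $\psi$ and using \eqref{eq:conj}, we get
$(\del_\om-\La)(W^{-1}\del_\psi K)\approx0$; note that $\del_\psi E\approx0$, because
$E\approx0$ and $E$ is bounded in a complex strip. As before, $W^{-1}\del_\psi K\approx k$
for a constant matrix $k$ with $\La k\approx0$. Averaging $\del_\psi K\approx Wk$ gives
$k\approx\iota$. Finally $\varpi(\del_iK,\del_jK)\approx(\iota^TY\iota)_{ij}$, and the
left-hand side has zero average by \eqref{eq:curl}.
\end{proof}

Set $M:=-\del_\be^2U$ and, for $w\in\RRR^r$,
\[
\xi(w):=\av{W^{-1}(w\cdot\del_\be)K}=(0,w,0,0)+O(\e|w|).
\]

\begin{lemma}\label{lem:hess}
Assume Property $N$. Let $w\in\RRR^r$ and $\eta\in\RRR^{2n}$ be unit vectors, with
$\iota^TY\eta=0$. Then
\[
\iota^TY\xi(w)\approx0,\qquad \eta\cdot S\xi(w)\approx\eta_\be\cdot Mw,\qquad
|\xi(w)_\be-w|\le C|\e||Mw|+C_mN^{-m}.
\]
\end{lemma}

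\begin{proof}
Let a prime denote $w\cdot\del_\be$ at fixed $a$, and write $K'=W\phi$, so that
$\av\phi=\xi(w)$. By \eqref{eq:dA} one has $\av{\varpi(\del_iK,K')}=0$. With
Lemma \ref{lem:sym}, this is the first relation.

Differentiating $E$ and using \eqref{eq:conj} and \eqref{eq:sym2}, we obtain
\begin{equation}\label{eq:phi}
(\del_\om-\La)\phi\approx-\iota\om'-W^{-1}\la',\qquad\la'\approx(0,0,0,Mw).
\end{equation}
Take the average and multiply by $Y$. By \eqref{eq:sym1},
\[
S\xi(w)\approx Y\iota\om'+J\la'\approx Y\iota\om'+(0,Mw,0,0).
\]
Since $\eta\cdot Y\iota\om'=0$, the second relation follows.

The non-zero modes of $W^{-1}$ are $O(\e)$ and decay exponentially. Hence \eqref{eq:phi},
(b) and the analyticity of $\phi$ give $|\phi-\av\phi|\le C|\e||Mw|+C_mN^{-m}$. The
$\be$-component of $\av{K'}=\av\phi+\av{W(\phi-\av\phi)}$ is $w$, and this gives the
third relation.
\end{proof}

\begin{rmk}
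This is where fixing the actions matters. It forces $\xi(w)$ to satisfy the same
constraint as $\eta$, so that the unknown variation $\om'$ of the frequency drops out of
the quadratic form $\xi(w)\cdot S\xi(w)$.
\end{rmk}

\subsection{Bounds on the exponents}

\begin{lemma}\label{lem:real}
Assume Property $N$ and $\del_\be^2U\le s\uno$ at $(\be,a)$, with $0\le s\le1$. Then for
every $m$
\[
|\Imm\zeta|\le C_m(s+N^{-m})^{1/2n}\qquad\text{for all }\zeta\in\Sigma(\La).
\]
\end{lemma}

\begin{proof}
By (a), it suffices to show that $\La$ is within $C_m(s+N^{-m})$ of a matrix with real
spectrum. Decompose $\RRR^{2n}=\calT\oplus\calN\oplus\calT'$, where $\calT$ and $\calT'$ are
the coordinate subspaces of $\al$ and $A$, and
\[
\calN:=\{\xi:\ \xi_\al=0,\ \iota^TY\xi=0\}.
\]
Since $\iota^TY\xi=\xi_A+O(\e|\xi|)$, the space $\calN$ is an $O(\e)$-small graph over the
coordinates $(\be,B)$. The projection $\pi$ onto $\calN$ does not change these
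coordinates. Since $\iota^TY\iota\approx0$, a bounded vector $\xi$ with
$\iota^TY\xi\approx0$ has $\calT'$-component $\approx0$.

By Lemma \ref{lem:sym} one has $\La\iota\approx0$ and
$\iota^TY\La=\iota^TS\approx(S\iota)^T\approx0$. Therefore, in the above decomposition,
\[
\La\approx\begin{pmatrix}0&*&*\\0&\La_\calN&*\\0&0&0\end{pmatrix},\qquad
\eta\cdot Y\La_\calN\xi\approx\eta\cdot S\xi\quad\text{for unit }\xi,\eta\in\calN ,
\]
and only $\La_\calN$ has to be studied. Split $\calN=\calV\oplus\calV'$, with
\[
\calV:=\{\pi\xi(w):w\in\RRR^r\},\qquad\calV':=\{\eta\in\calN:\eta_\be=0\}.
\]
These subspaces are $O(\e)$-close to the coordinate subspaces of $\be$ and $B$.

Both $\calV$ and $\calV'$ are isotropic for $Y$. For $r=1$ this is obvious. In the
reversible case $\varrho J\varrho=-J$ gives $\varrho Y\varrho=-Y$, so the two eigenspaces
$\{\xi_\al=\xi_B=0\}$ and $\{\xi_\be=\xi_A=0\}$ of $\varrho$ are isotropic. By
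Lemma \ref{lem:kam}(iii) the vector $\xi(w)$ lies in the first one, and hence so does
$\pi\xi(w)$. Since the second one is isotropic, the coordinate subspace of $B$ lies in
$\calN$; hence it equals $\calV'$, which is then isotropic.

We can therefore choose bases of $\calV$ and $\calV'$, $O(\e)$-close to the standard ones,
in which the restriction of $Y$ to $\calN$ is the standard symplectic matrix. Let us
compute $S$ in these bases. By Lemma \ref{lem:hess} the $\calT'$-component of $\xi(w)$ is
$\approx0$. Since also $S\iota\approx0$, we have
\[
\eta\cdot S\pi\xi(w)\approx\eta_\be\cdot Mw\qquad\text{for unit }\eta\in\calN,\ w\in\RRR^r .
\]
Taking $\eta\in\calV'$ and using $S^T\approx S$, we see that the off-diagonal blocks of
$S$ are $\approx0$. Taking $\eta=\pi\xi(w)$ we get
\[
\pi\xi(w)\cdot S\pi\xi(w)\ge w\cdot Mw-C|\e||Mw|^2-C_mN^{-m}\ge-C_m(s+N^{-m}).
\]
In the last step we used $M+s\uno\ge0$, which implies
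$|Mw|^2\le C\,w\cdot(M+s\uno)w+2s^2$. On $\calV'$ the form $S$ equals
$-\del_B^2H_0+O(\e)$.

Thus, up to an error $C_m(s+N^{-m})$, the restriction of $S$ to $\calN$ and the matrix
$\La_\calN$ are
\[
\begin{pmatrix}Q_1&0\\0&-Q_2\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}0&Q_2\\Q_1&0\end{pmatrix},
\]
with $Q_1\ge0$ and $Q_2>0$ symmetric. The square of the second matrix has the same
eigenvalues as $Q_2^{1/2}Q_1Q_2^{1/2}\ge0$. So the second matrix has real spectrum.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Removal of the cut-off functions}\label{sec:4}

Define
\[
\Phi(a):=\max_{\be\in\TTT^r}U(\be,a).
\]
By Lemma \ref{lem:var}, the frequency of a maximising torus should be $\nabla\Phi(a)$.
But $\Phi$ may have corners, so we must first show that most frequencies are of this
form. We take the ball $\Omega$ so small that $\om\mapsto A_\om$ is defined and Lipschitz
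on $2\Omega$, with values in $\frac12\gotB$.

\subsection{Choice of the actions}

The proof of the next lemma uses touching paraboloids, as in the
Alexandrov--Bakelman--Pucci estimate \cite{CC}.

\begin{lemma}\label{lem:contact}
There is a set $Z\subset\Omega$, with $\meas Z\le C|\e|$, such that for each
$\om_*\in\Omega\setminus Z$ there exists $a\in\frac12\gotB$ with $|a-A_{\om_*}|\le C|\e|$ and
\begin{equation}\label{eq:contact}
\Phi(a')\le\Phi(a)+\om_*\cdot(a'-a)+C|a'-a|^2\qquad\text{for all }a'\in\gotB .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed smooth function with compact support in the interior of $2\gotB$ and
equal to $1$ on $\gotB$. For $a\in\RRR^d$ set
\[
G(a):=\max_\be\,\chi(a)\bigl(U(\be,a)-h(a)\bigr),\qquad
u(a):=\frac{|a|^2}{2}-\frac{G(a)}{\kappa},
\]
where $\kappa>0$ is a constant, independent of $\e$, to be fixed. At each point, $G$ is
touched from below by a function which is $O(\e)$ in $C^2(\RRR^d)$. Hence for each $a$
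there is $b(a)=a+O(\e)$ such that
\begin{equation}\label{eq:upper}
u(t)\le u(a)+b(a)\cdot(t-a)+\frac{\Theta}{2}|t-a|^2\quad\text{for all }t\in\RRR^d,
\qquad\Theta:=1+C|\e| .
\end{equation}
Let $\Gamma$ be the closed set of the points at which $u$ is touched from below, on the
whole of $\RRR^d$, by an affine function. By \eqref{eq:upper}, the slope of this function at
$a\in\Gamma$ is $b(a)$. For every $b\in\RRR^d$ the function $u(t)-b\cdot t$ has a minimum, so
$b(\Gamma)=\RRR^d$.

Let $a_1,a_2\in\Gamma$ and $b_i=b(a_i)$. For all $t$,
\[
u(a_1)+b_1\cdot(t-a_1)\le u(t)\le u(a_2)+b_2\cdot(t-a_2)+\frac{\Theta}{2}|t-a_2|^2 .
\]
Choose $t=a_2+(b_1-b_2)/\Theta$, and add the inequality obtained by exchanging the indices.
The result is $|b_1-b_2|^2\le\Theta\,(b_1-b_2)\cdot(a_1-a_2)$, so $b$ is $\Theta$-Lipschitz
on $\Gamma$. Since $b(\Gamma\cap\gotB)\supset(1-C|\e|)\gotB$, we get
$(1-C|\e|)^d\meas\gotB\le\Theta^d\meas(\Gamma\cap\gotB)$, that is
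\[
\meas(\gotB\setminus\Gamma)\le C|\e| .
\]

On $\Gamma$ the map $\ell(a):=\kappa(a-b(a))$ is $O(\e)$ and $3\kappa$-Lipschitz. The
definition of $\Gamma$ reads
\begin{equation}\label{eq:Gup}
G(t)\le G(a)+\ell(a)\cdot(t-a)+\frac{\kappa}{2}|t-a|^2,\qquad a\in\Gamma,\ t\in\RRR^d .
\end{equation}
Extend $\ell$, component by component, to a map on $\RRR^d$ which is $O(\e)$ and
$3\sqrt d\,\kappa$-Lipschitz. Fix $\kappa$ so small that, for each $\om_*\in\Omega$, the map
$a\mapsto A_{\om_*-\ell(a)}$ is a contraction of $\RRR^d$. Its fixed point $a$ lies in
$\frac12\gotB$, is $O(\e)$-close to $A_{\om_*}$, and satisfies $\nabla h(a)+\ell(a)=\om_*$.

Define $Z:=\Omega\cap(\nabla h+\ell)(\gotB\setminus\Gamma)$. Then $\meas Z\le C|\e|$, because
$\nabla h+\ell$ is Lipschitz. If $\om_*\notin Z$, the fixed point belongs to $\Gamma$. Since
$\Phi=h+G$ on $\gotB$, \eqref{eq:Gup} gives \eqref{eq:contact}.
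\end{proof}

\subsection{Choice of the phase}

Fix $\om_*\in\Omega_\gamma\setminus Z$ and the corresponding $a$, and set
\[
\delta=\delta(\be):=\Phi(a)-U(\be,a),\qquad 0\le\delta\le C|\e| .
\]
We show that the closer the energy is to its maximum, the later the cut-offs act.

\begin{lemma}\label{lem:boot}
For every $\be\in\TTT^r$, at the point $(\be,a)$ one has
\begin{equation}\label{eq:gla}
|\del_\be U|+|\del_aU-\om_*|\le C\delta^{1/2},\qquad\del_\be^2U\le C\delta^{1/2}\uno .
\end{equation}
Moreover Property $N$ holds with $N=\delta^{-1/(2\tau_1)}$, that is with $N=\infty$ if
$\delta=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:contact} the function
\[
(\be',a')\mapsto\Phi(a)+\om_*\cdot(a'-a)+C|a'-a|^2-U(\be',a')
\]
is non-negative on $\TTT^r\times\gotB$, has bounded derivatives, and equals $\delta$ at
$(\be,a)$. By Taylor's formula its gradient there is at most $\delta/t+Ct$ for all small
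$t>0$. This gives the first bound. Similarly, for a unit vector $w$,
\[
-2\delta(\be)\le\delta(\be+tw)+\delta(\be-tw)-2\delta(\be)
=-t^2\,w\cdot\del_\be^2U\,w+O(t^4),
\]
and optimising in $t$ gives the second bound.

Suppose that Property $N$ holds for some finite $N$ such that
$\delta^{1/2}\le N^{-\tau_1}$. By \eqref{eq:gla} and Lemmas \ref{lem:var} and \ref{lem:real},
\[
|\om-\om_*|\le CN^{-\tau_1},\qquad|\Imm\zeta|\le CN^{-\tau-2}\quad
\text{for }\zeta\in\Sigma(\La).
\]
Then for $0<|\nu|\le2N$
\[
|\ii\,\om\cdot\nu-\zeta|\ge|\om_*\cdot\nu|-|(\om-\om_*)\cdot\nu|-|\Imm\zeta|
\ge\gamma|\nu|^{-\tau}-CN^{-\tau-2}\ge\frac{\gamma}{2}|\nu|^{-\tau},
\]
provided $N\ge N_*$, where $N_*$ is a constant. So Property $2N$ holds.

On the other hand $\om=\om_*+O(\e)$, and $\La$ is $O(\e)$-close to a nilpotent matrix. By
(a), Property $N_*$ holds for all $\be$ if $\e$ is small. Starting from $N_*$, we can
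double $N$ until it exceeds $\delta^{-1/(2\tau_1)}$, and indefinitely if $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\be$ be any maximum point of $U(\cdot,a)$, so that $\delta(\be)=0$. By
Lemma \ref{lem:boot}, Property $\infty$ holds. Hence $E=R=0$ by Lemma \ref{lem:kam}(ii).
By Lemma \ref{lem:var} and \eqref{eq:gla} one has $\la=0$ and $\om=\om_*$. Thus $K$ is an
invariant torus with frequency $\om_*$. By Lemma \ref{lem:real} with $s=0$ it has real
exponents. Finally $v=O(\e)$ and $\bar I=(a,B(a))+O(\e)=I_{\om_*}+O(\e)$, which gives
\eqref{eq:close}.
\end{proof}

\subsection{The Mather set}

Keep $\om_*$ and $a$ fixed, and regard $K$ as a function of $(\psi,\be)\in\TTT^n$. The map
$K_\theta$ is a diffeomorphism of $\TTT^n$ close to the identity, so the auxiliary tori fill a
graph over $\TTT^n$. In general this graph is neither invariant nor Lagrangian. We correct it
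to a subsolution of the Hamilton--Jacobi equation; the use of subsolutions to locate
minimisers is classical, see for instance \cite{FS}.

\begin{lemma}\label{lem:sub}
There is a smooth closed one-form $\hat I(\theta)\cdot\dd\theta$ on $\TTT^n$ such that
\[
|\hat I(K_\theta)-K_I|\le C|\e|\,\delta^{1/2},\qquad
H(K_\theta,\hat I(K_\theta))\le\Phi(a)-\frac{\delta}{2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:boot}, the relations of Lemmas \ref{lem:var} and \ref{lem:sym}, and
$E\approx0$, now hold at every point, if $F\approx G$ is taken to mean
$|F-G|\le C_m\delta^m$ for all $m$. Since $\delta=O(\e)$, such errors are $O(\e\delta)$.

Relations of this kind, between functions whose derivatives are all bounded by constants,
can be differentiated in $(\psi,\be)$. To see this, compare the derivative with a difference
quotient of step $\delta^m$ and use that $\delta$ is Lipschitz; where $\delta=0$, let the
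step tend to zero.

Write $U'=\del_\be U$ and $U''=\del_\be^2U$. For a bounded vector $\eta$, Lemma \ref{lem:var}
gives
\begin{equation}\label{eq:dH}
\nabla H(K)\cdot\eta\approx\varpi(\del_\om K,\eta)+U'\cdot\eta_\be .
\end{equation}
Take $\eta=\del_iK$. By \eqref{eq:sym2} we get $\del_i(H(K))\approx U'\cdot\del_iv_\be$, and
hence
\begin{equation}\label{eq:HK}
H(K)\approx U+U'\cdot v_\be .
\end{equation}
Now take $\eta=\del_{\be_j}K$ in \eqref{eq:dH}, and compare with the $\be_j$-derivative of
\eqref{eq:HK}. This yields
\begin{equation}\label{eq:mixed}
\varpi(\del_\om K,\del_{\be_j}K)\approx(U''v_\be)_j .
\end{equation}

Write $K_I\cdot\dd K_\theta=p\cdot\dd\psi+q\cdot\dd\be$, where $\dd$ is now the differential in
$(\psi,\be)$. Then $\av p=a$, and $\del_jp_i-\del_ip_j\approx0$ by \eqref{eq:curl} and
\eqref{eq:sym2}. Hence $p\approx a+\del_\psi u$, where
$u:=\Delta_\psi^{-1}\operatorname{div}_\psi p$ has zero average.

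The one-form $\av q\cdot\dd\be$ on $\TTT^r$ is closed. For $r=1$ this is obvious, and in the
reversible case $q$ is odd in $\psi$, so that $\av q=0$. Set $\mu:=q-\av q-\del_\be u$. It has
zero average and is $O(\e)$, together with each derivative. Since
\[
\varpi(\del_iK,\del_{\be_j}K)=\del_{\be_j}p_i-\del_iq_j\approx-\del_i\mu_j,
\]
relation \eqref{eq:mixed} becomes $\del_\om\mu\approx-U''v_\be$.

Let $g$ be the solution with zero average of $\del_{\om_*}g=v_\be$. As $\om_*\in\Omega_\gamma$,
the function $g$ is smooth and $O(\e)$, together with each derivative. By Lemma \ref{lem:var}
and \eqref{eq:gla} one has $\om-\om_*=O(\delta^{1/2})$. Therefore
\[
\del_{\om_*}(\mu+U''g)\approx(\om_*-\om)\cdot\del_\psi\mu=O(\e\delta^{1/2}),
\]
together with each $\psi$-derivative. Inverting $\del_{\om_*}$ we get
$\mu+U''g=O(\e\delta^{1/2})$.

Define $\hat I$ by
\[
\hat I(K_\theta)\cdot\dd K_\theta:=a\cdot\dd\psi+\av q\cdot\dd\be+\dd(u-U'\cdot g).
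\]
The right-hand side is closed. The difference $D:=\hat I(K_\theta)-K_I$ satisfies
\[
D\cdot\dd K_\theta\approx-U'\cdot\dd g-(\mu+U''g)\cdot\dd\be .
\]
By \eqref{eq:gla} it follows that $D=O(\e\delta^{1/2})$. Moreover
$\del_IH(K)\approx\del_\om K_\theta$, because $\la_\theta=0$. Hence
\[
D\cdot\del_IH(K)\approx-U'\cdot\del_\om g=-U'\cdot v_\be+O(\e\delta).
\]
This cancels the oscillating term in \eqref{eq:HK}. By Taylor's formula
\[
H(K_\theta,\hat I(K_\theta))=H(K)+D\cdot\del_IH(K)+O(|D|^2)=U+O(\e\delta)
=\Phi(a)-\delta+O(\e\delta),
\]
and the assertion follows for $\e$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\mathcal M$ be the union of the tori $K(\TTT^d,\be)$ with $\delta(\be)=0$. It is compact
and non-empty. The tori are disjoint, because $K_\theta$ is a diffeomorphism, and by the proof of
Theorem \ref{thm:1} each has the required properties. By Lemma \ref{lem:sub} and \eqref{eq:HK},
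one has $H(\theta,\hat I(\theta))\le\Phi(a)$, and $\mathcal M$ is exactly the part of the graph
of $\hat I$ where equality holds.

Let $c\in\RRR^n$ be the cohomology class of $\hat I\cdot\dd\theta$, and let $\mathfrak m$ be an
invariant probability measure with rotation vector $(\om_*,0)$. Exact forms have zero average
with respect to $\mathfrak m$. So the Legendre inequality gives
\begin{equation}\label{eq:fenchel}
\int L\,\dd\mathfrak m\ge
\int\bigl(\hat I(\theta)\cdot\dot\theta-H(\theta,\hat I(\theta))\bigr)\,\dd\mathfrak m
\ge c\cdot(\om_*,0)-\Phi(a).
\end{equation}
By strict convexity, the first inequality is an equality if and only if $\mathfrak m$ is carried
by the graph of $\hat I$. Both are equalities if and only if $\mathfrak m$ is carried by
$\mathcal M$. Each torus in $\mathcal M$ is the support of an invariant probability measure with
rotation vector $(\om_*,0)$, so the lower bound is attained. Hence the Mather set is
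$\mathcal M$.
\end{proof}

We conclude with two examples, both of the type introduced by Ma\~n\'e \cite{Mn}. In each of
them $H$ is constant on a torus $I=\mathrm{const}$. That torus is then invariant and, as in
\eqref{eq:fenchel}, every invariant measure on it is minimising.

\begin{rmk}\label{rmk:sharp1}
The order of $\meas Z$ in Theorem \ref{thm:2} cannot be improved. Take $r=1$ and
\[
H=\tfrac12|I|^2+\e(A_1-1)\cos\be .
\]
On the torus $A=(1,\om_2,\dots,\om_d)$, $B=0$ one has $\dot\al_1=1+\e\cos\be$ and $\dot\be=0$.
If $|\om_1-1|<|\e|$, this torus carries an invariant measure with full support and rotation
vector $(\om,0)$. For all such $\om$ the Mather set contains orbits whose rotation vector is not
$(\om,0)$.
\end{rmk}

\begin{rmk}\label{rmk:sharp2}
Condition \ref{cond:2} was needed at two points: for the isotropy of $\calV$ and $\calV'$ in
Lemma \ref{lem:real}, and for the closedness of $\av q\cdot\dd\be$ in Lemma \ref{lem:sub}. It
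cannot be dropped from Theorem \ref{thm:2}. Take $r=2$, $\e\ne0$ and
\[
H=\tfrac12|I|^2+\e(B_1\cos\be_2+B_2\sin\be_2).
\]
On the torus $I=(\om,0)$ the sets $\be_2=0$ and $\be_2=\pi$ are invariant, with
$\dot\be_1=\e$ and $\dot\be_1=-\e$ respectively. The mean of their Haar measures is minimising
and has rotation vector $(\om,0)$. So the conclusion of Theorem \ref{thm:2} fails for every
$\om$. For non-reversible perturbations with $r\ge2$, the tori of dimension $d$ must in general
be sought outside the Mather set.
\end{rmk}

\begin{thebibliography}{99}\small

\bibitem{BK} D. Bernstein, A. Katok,
\emph{Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian
systems with convex Hamiltonians}, Invent. Math. \textbf{88} (1987), 225--241.

\bibitem{CC} L.A. Caffarelli, X. Cabr\'e,
\emph{Fully nonlinear elliptic equations}, American Mathematical Society, Providence, 1995.

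\bibitem{C1} C.-Q. Cheng,
\emph{Birkhoff--Kolmogorov--Arnold--Moser tori in convex Hamiltonian systems},
Comm. Math. Phys. \textbf{177} (1996), 529--559.

\bibitem{C2} C.-Q. Cheng,
\emph{Lower dimensional invariant tori in the regions of instability for nearly integrable
Hamiltonian systems}, Comm. Math. Phys. \textbf{203} (1999), 385--419.

\bibitem{CW} C.-Q. Cheng, S. Wang,
\emph{The surviving of lower dimensional tori from a resonant torus of Hamiltonian systems},
J. Differential Equations \textbf{155} (1999), 311--326.

\bibitem{CKLY} F. Cong, T. K\"upper, Y. Li, J. You,
\emph{KAM-type theorem on resonant surfaces for nearly integrable Hamiltonian systems},
J. Nonlinear Sci. \textbf{10} (2000), 49--68.

\bibitem{CFG} L. Corsi, R. Feola, G. Gentile,
\emph{Lower-dimensional invariant tori for perturbations of a class of non-convex Hamiltonian
functions}, J. Stat. Phys. \textbf{150} (2013), 156--180.

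\bibitem{CG1} L. Corsi, G. Gentile,
\emph{Response solutions for arbitrary quasi-periodic perturbations with Bryuno frequency
vector}, arXiv:1011.0933.

\bibitem{CG2} L. Corsi, G. Gentile,
\emph{Resonant tori of arbitrary codimension for quasi-periodically forced systems},
arXiv:1403.2872.

\bibitem{DJL} J. Du, S. Ji, Y. Li,
\emph{Melnikov's persistence for completely degenerate Hamiltonian systems}, arXiv:2301.00206.

\bibitem{E} L.H. Eliasson,
\emph{Biasymptotic solutions of perturbed integrable Hamiltonian systems},
Bol. Soc. Brasil. Mat. \textbf{25} (1994), 57--76.

\bibitem{FS} A. Fathi, A. Siconolfi,
\emph{Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation},
Invent. Math. \textbf{155} (2004), 363--388.

\bibitem{G} G. Gentile,
\emph{Degenerate lower-dimensional tori under the Bryuno condition},
Ergodic Theory Dynam. Systems \textbf{27} (2007), 427--457.

\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva,
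\emph{KAM theory without action-angle variables}, Nonlinearity \textbf{18} (2005), 855--895.

\bibitem{Mn} R. Ma\~n\'e,
\emph{On the minimizing measures of Lagrangian dynamical systems},
Nonlinearity \textbf{5} (1992), 623--638.

\bibitem{Ma} J.N. Mather,
\emph{Action minimizing invariant measures for positive definite Lagrangian systems},
Math. Z. \textbf{207} (1991), 169--207.

\bibitem{Mo} J. Moser,
\emph{Convergent series expansions for quasi-periodic motions},
Math. Ann. \textbf{169} (1967), 136--176.

\bibitem{PK} P.I. Plotnikov, I.V. Kuznetsov,
\emph{Kolmogorov's theorem for low-dimensional invariant tori of Hamiltonian systems},
Dokl. Math. \textbf{84} (2011), 498--501.

\bibitem{P} J. P\"oschel,
\emph{Integrability of Hamiltonian systems on Cantor sets},
Comm. Pure Appl. Math. \textbf{35} (1982), 653--696.

\bibitem{QLY} W. Qian, Y. Li, X. Yang,
\emph{Quasiperiodic Poincar\'e persistence at high degeneracy}, arXiv:2111.11619.

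\bibitem{Tre} D.V. Treshchev,
\emph{The mechanism of destruction of resonance tori of Hamiltonian systems},
Math. USSR-Sb. \textbf{68} (1991), 181--203.

\bibitem{Tru} F. Trujillo,
\emph{Surviving lower dimensional tori of an invariant resonant torus with any number of
resonances}, arXiv:2109.10064.

\end{thebibliography}

\end{document}
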